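# Stable Linear Probing: A Tight Bound for Insertions and Near-Tight Bounds with Deletions

Claude

*Autonomous unpublished manuscript*

## Abstract

A hash table is *stable* if it never moves a key. Krapivin, Kuszmaul and Wang showed that the optimal worst-case expected insertion cost of stable linear probing at load $1-1/x$ lies between $\Omega(x\sqrt{\log x})$ and $O(x\log x)$. We prove that it is $\Theta(x\sqrt{\log x})$.

We then give a stable table that also supports deletions. For an obliviously chosen sequence in which no key is inserted twice, every operation has expected cost $O(x\log^2x)$. We prove a lower bound of $\Omega(x\log^{3/2}x)$ in this setting, so deletions are strictly harder. Finally, we extend the insertion-only lower bound to arbitrary hash distributions, answering a question of Zamir.

## 1. Introduction

A linear-probing table has $n$ slots arranged in a cycle. Each key $u$ has a random home slot $h(u)$, and a query scans $h(u),h(u)+1,\ldots$. The *displacement* of $u$ is the clockwise distance from $h(u)$ to its slot.

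At most $N=\lfloor(1-1/x)n\rfloor$ keys are present at once, and $x\ge2$ is known in advance. Hash functions are fully random, and the operation sequence is independent of them.

### Previous results

Greedy insertion has worst-case expected cost $\Theta(x^2)$ [Knu63]. Krapivin, Kuszmaul and Wang [KKW26] gave a stable non-greedy strategy for $x\le n^{0.49}$. Its expected costs are $O(x\log x)$ per insertion, $O(x)$ amortized, and $O(x\log^2x)$ per negative query. They also proved that, under uniform hashing, some insertion must have expected cost $\Omega(x\sqrt{\log x})$.

Concurrently, Zamir [Zam26] obtained $O(x\log^3x)$ with two-sided scans and asked whether $O(x)$ is possible. His model allows nonuniform hashes, a case that [KKW26] leaves open.

With deletions, graveyard hashing achieves $O(x)$ [BKK21], and ordered linear probing with tombstones achieves $\Theta(x\log^{3/2}x)$ amortized [BrK24]. Both move keys. Sanders [San18] proposed a stable variant and studied it experimentally. Continuous models of *random* deletions are analyzed in [CGS93, Kan26]. We know of no earlier $o(x^2)$ bound for stable linear probing under arbitrary deletions.

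### New results

**Theorem 1.** For $x\le n^{0.49}$, there is a stable linear-probing table in which each of the first $N$ insertions, and each positive query, has expected cost $O(x\sqrt{\log x})$. The amortized expected insertion cost is $O(x)$. Each negative query has expected cost $O(x\log^{1/2+\delta}x)$ for every fixed $\delta>0$.

The insertion bound matches the lower bound of [KKW26].

**Theorem 2.** For $x\le n^{0.3}$, there is a stable linear-probing table with the following guarantee. In any sequence of at most $\exp(n^{0.09})$ insertions, deletions and queries in which no key is inserted twice, every operation has expected cost $O(x\log^2x)$.

**Theorem 3.** For sufficiently large $x\le n^{0.3}$ and every stable strategy, there is a sequence of $O(n)$ updates, with no key inserted twice, in which some key has expected displacement $\Omega(x\log^{3/2}x)$.

**Theorem 4.** Let $x\le n^{0.49}$ be sufficiently large. Suppose homes are drawn independently from an arbitrary distribution, and keys may be placed on either side of their homes. For every stable strategy, one of the first $N$ inserted keys has expected distance $\Omega(x\sqrt{\log x})$ from its home.

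### Model and scope

The lower bounds apply to online strategies with unlimited memory.

In the upper bounds, cost is the number of probes. Each operation works in one contiguous stretch containing $h(u)$ and pays for every slot of that stretch. The stretch starts at $h(u)$, except for a rare event during updates in Theorem 2.

Unlike the table of [KKW26], ours keep $O(\log n)$-bit words of metadata in $O(n/x)$ of their spare slots. These slots are counted in $n$. Only $O(\log x)$ words are kept outside the table.

Theorem 2 does not cover reinsertion of a deleted key. That case, and the $\sqrt{\log x}$ gap between Theorems 2 and 3, remain open.

## 2. Common layout

We may assume that $n$ and $x$ exceed any fixed constant, since a table built for a larger $x$ also handles a smaller one.

Both tables have a parameter $m$. Put $b=n/m$. For $i\in\mathbb Z_m$, *signpost* $i$ consists of $\kappa=O(1)$ reserved slots starting at slot $\lceil ib\rceil$. *Bucket* $i$ consists of the remaining slots before signpost $i+1$. It has at least $b'=\lfloor b\rfloor-\kappa$ slots. Our choices of $m$ ensure $mb'>N$.

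Let $U(u)$ be an independent hash, uniform on $[0,1)$, and put
$$z(u)=\frac{h(u)+U(u)}{b},\qquad \iota(u)=\lfloor z(u)\rfloor+1 .$$
Then $z(u)$ is uniform on $[0,m)$. The *home signpost* $\iota(u)$ is uniform on $\mathbb Z_m$ and lies $O(b)$ slots after $h(u)$.

We identify functions on $\mathbb Z_m$ with periodic functions on $\mathbb Z$, and write $\nabla f(i)=f(i)-f(i-1)$.

## 3. The optimal insertion algorithm

Buckets have size $\Theta(x)$, and insertions are divided into $\Theta(\log x)$ phases of halving length. We correct the random fluctuations of each phase by pushing the keys of the next phase forward.

The correction is partial. Leaving an error of $\theta$ keys per bucket costs about $1/\theta$ buckets of displacement. The errors are charged to a reserve of one free slot per bucket. They accumulate like a random walk, so we can afford $\theta\approx1/\sqrt{\log x}$. Where the reserve is low, we correct more precisely, and so it never runs out.

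### 3.1 A smoothing lemma

**Lemma 1.** There is an absolute constant $B$ with the following property. Let $\mu\ge1$, and let $w:\mathbb Z_m\to(0,1]$ satisfy $|\nabla w|\le w^3/(2\mu)$ and $\sum_iw(i)^2/\mu\ge1$. For every $Y_0:\mathbb Z_m\to\mathbb R$ with $|\nabla Y_0|\le w$, there is $Y:\mathbb Z_m\to\mathbb R$ such that, pointwise,
$$0\le Y_0-Y\le B\mu/w,\qquad |\nabla Y|\le Bw,\qquad |\nabla\nabla Y|\le Bw^3/\mu .$$

*Proof.* Give $i$ the weight $w(i)^2/\mu\le1$. Cut the cycle into arcs $(y_k,y_{k+1}]$ of weight between 1 and 3, and extend the cuts periodically.

The hypothesis gives $|\nabla\ln w|\le w^2/\mu$. Thus $w$ varies by at most a constant factor on any three consecutive arcs. These arcs have length $\Theta(\mu/w^2)$, and $Y_0$ varies by $O(\mu/w)$ on their union.

Let $c_k$ be the minimum of $Y_0$ on $[y_{k-1},y_{k+1}]$. For $t\in[0,1]$, set
$$Y\bigl(y_k+t(y_{k+1}-y_k)\bigr)=c_k+(c_{k+1}-c_k)(3t^2-2t^3).$$
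On this arc, both $c_k$ and $c_{k+1}$ lie between $Y_0-O(\mu/w)$ and $Y_0$. The function $Y$ is continuously differentiable, with $|Y'|=O(w)$ and, between cuts, $|Y''|=O(w^3/\mu)$. Restrict it to the integers. ∎

### 3.2 The algorithm

Let $K$ and $j_0$ be sufficiently large constants, and put $m=\lfloor n/(Kx)\rfloor$. Then $Kx\le b\le2Kx$ and $m/b=\Omega(n^{0.02})$. Let $J=\Theta(\log x)$ be the least integer with $b2^{-J}\le K/4$.

**Phases.** Choose $T$ uniformly in $[b-K/2-1,\ b-K/2]$, and put
$$\mu_j=T2^{-j},\qquad \tau_j=T-\mu_j,\qquad \theta_j=\frac1{j_0+\min(j,\sqrt J)} .$$
For $j\le J$ we have $\mu_j\ge K/16$. Also $\sum_{j\le J}\theta_j^2=O(1)$ and $\sum_{j\le J}\theta_j=O(\sqrt J)$.

Give insertion $k$ an artificial time $t_k$, where $t_0=0$ and the gaps $t_k-t_{k-1}$ are independent exponentials of mean $1/m$. Phase $j$, for $1\le j\le J$, consists of the insertions with times in $(\tau_{j-1},\tau_j]$. Only the $J$ indices at which phases end need to be stored.

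The pairs $(t_k,z(u_k))$ form a Poisson process of unit intensity. For the analysis, continue this process to time $\tau_J$ with imaginary keys, which are counted but not stored.

**Inserting a key.** During phase $j$, signpost $i$ holds a *flow* $G_j(i)\ge0$ and a *reserve* $\rho_j(i)>0$. Initially $G_1=0$ and $\rho_1=1$. We will maintain
$$q_j:=\mu_j-\nabla G_j\in[0,2\mu_j]. \tag{1}$$

A key $u$ scans forward to the first signpost $i$ with
$$a_i:=i-G_j(i)/\mu_j>z(u).$$
We say that $u$ is *sent* to $i$. It increments a counter there and takes the first free bucket slot after that signpost. Any insertion later than $\tau_J$ uses flow zero.

Since $a_i\le i$, no signpost before $\iota(u)$ qualifies. Also $a_i-a_{i-1}=q_j(i)/\mu_j$. Thus the keys sent to $i$ are those with $z(u)\in[a_{i-1},a_i)$, an interval of length at most 2.

Let $S_j(i)$ be the number of keys sent to $i$ in phase $j$. Let $\mathbb E_j$ denote expectation given $T$ and the earlier phases. Under this conditioning, the $S_j(i)$ are independent Poisson variables with means $q_j(i)$.

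**Planning the next phase.** The first insertion after phase $j<J$ scans the whole table and performs these steps.

1. Let $\chi_j$ be $S_j-q_j$ truncated to $[-\mu_j/40,\mu_j/40]$. Put $\zeta_j=\chi_j-\mathbb E_j\chi_j$. Let $\bar\zeta_j$ be the average of $\zeta_j$ over $\mathbb Z_m$, and put $\xi_j=\zeta_j-\bar\zeta_j$.
2. Choose $X:\mathbb Z_m\to\mathbb R$ with $\nabla X=\xi_j$, and put $w_j=\theta_j\min(\rho_j,1)$.
3. Let $d$ be the shortest-path metric on the cycle in which edge $\{i-1,i\}$ has length $w_j(i)$. Put $Y_0(i)=\min_{i'}\bigl(X(i')+d(i,i')\bigr)$. Then $Y_0\le X$ and $|\nabla Y_0|\le w_j$.
4. Obtain $Y$ from Lemma 1, with $\mu=\mu_j$ and $w=w_j$. Set
$$G_{j+1}=X-Y,\qquad \rho_{j+1}=\rho_j-\nabla Y .$$

We also use the notation of step 1 for $j=J$. The definitions give
$$q_{j+1}=\mu_{j+1}-\xi_j+\rho_j-\rho_{j+1}. \tag{2}$$
Furthermore, $|\zeta_j|\le\mu_j/20$ and $|\xi_j|\le\mu_j/10$. The $\zeta_j(i)$ are conditionally independent, with mean zero and variance at most $2\mu_j$. Hence
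$$\mathbb E_je^{\lambda\zeta_j(i)}\le e^{2\mu_j\lambda^2}\qquad\text{for }|\lambda|\le1/\mu_j. \tag{3}$$

### 3.3 The planning step is always valid

**Lemma 2.** For every $j\le J$ and every outcome, $G_j\ge0$, condition (1) holds, $\rho_j$ has average 1, and
$$\rho_j\ge\prod_{k<j}(1-B\theta_k)\ge n^{-o(1)},\qquad |\nabla\rho_j|\le 2Bw_j^3/\mu_j. \tag{4}$$

*Proof.* The case $j=1$ is clear. Assume the claims for $j$. Then
$$|\nabla w_j|\le\theta_j|\nabla\rho_j|\le \frac{w_j^3}{2\mu_j},\qquad \sum_i\frac{w_j(i)^2}{\mu_j}\ge \frac mb\, n^{-o(1)}\ge1 .$$
So Lemma 1 applies. Since $Y\le Y_0\le X$, we have $G_{j+1}\ge0$.

The function $\nabla Y$ has average zero, and $|\nabla Y|\le B\theta_j\min(\rho_j,1)$. This gives the average and the lower bound for $\rho_{j+1}$. For large $j_0$ it also gives $w_{j+1}\ge0.95w_j$. Since $\mu_{j+1}=\mu_j/2$,
$$|\nabla\rho_{j+1}|\le\frac{3Bw_j^3}{\mu_j}\le\frac{2Bw_{j+1}^3}{\mu_{j+1}} .$$
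Finally, (2) gives $|q_{j+1}-\mu_{j+1}|\le\mu_{j+1}/5+1\le\mu_{j+1}$. ∎

### 3.4 The flows are small

Fix $p\ge1$. The symbol $C_p$ denotes a constant that depends only on $p$ and may change from line to line.

**Lemma 3.** $\displaystyle \mathbb E_j\sum_iG_{j+1}(i)^p\le C_p\sum_i\bigl(\mu_j/w_j(i)\bigr)^p$.

*Proof.* Drop the subscript $j$. By Lemma 1, it suffices to prove the bound for $X-Y_0$.

Fix $i$. Let $\mathcal I$ consist of the arcs $\{i+1,\ldots,i+r\}$ and $\{i-r+1,\ldots,i\}$ for $0\le r\le m$. Let $w_*(i)$ be the least average of $w$ on a nonempty arc in $\mathcal I$, and put
$$V=\max_{I\in\mathcal I}\Bigl(\Bigl|\sum_I\zeta\Bigr|-\tfrac12w_*(i)|I|\Bigr)\ge0 .$$
The whole cycle belongs to $\mathcal I$, so $|I|\,(|\bar\zeta|-w_*(i)/2)\le V$ for every $I\in\mathcal I$. Therefore
$$X(i)-Y_0(i)\le\max_{I\in\mathcal I}\Bigl(\Bigl|\sum_I\xi\Bigr|-w_*(i)|I|\Bigr)\le2V .$$

Take $\lambda=w_*(i)/(4\mu)$. For each direction and each sign, (3) shows that
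$$\exp\Bigl(\lambda\bigl(\pm\textstyle\sum_I\zeta-w_*(i)|I|/2\bigr)\Bigr)$$
is a supermartingale in $|I|$. Thus $V>v$ has conditional probability at most $4e^{-\lambda v}$, and $\mathbb E_jV^p\le C_p(\mu/w_*(i))^p$.

By Jensen's inequality, $w_*(i)^{-1/2}$ is at most the largest average of $w^{-1/2}$ on a nonempty arc in $\mathcal I$. The Hardy–Littlewood maximal operator is bounded on $\ell^{2p}$. Hence $\sum_iw_*(i)^{-p}\le C_p\sum_iw(i)^{-p}$. ∎

The next lemma is the source of the square root. A phase increases the potential by a relative amount $O(\theta_j^2)$, although it may change each reserve by a relative amount $\Theta(\theta_j)$.

**Lemma 4.** For every $j\le J$ and every value of $T$,
$$\frac1m\,\mathbb E\sum_i\bigl(G_j(i)/\mu_j\bigr)^p\le C_p\theta_j^{-p}.$$

*Proof.* Let $\Phi_j=\sum_i\rho_j(i)^{-p}$. Jensen's inequality gives $\Phi_j\ge m$, so $\sum_iw_j(i)^{-p}\le2\theta_j^{-p}\Phi_j$. By Lemma 3,
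$$\mathbb E_j\sum_iG_{j+1}(i)^p\le C_p(\mu_j/\theta_j)^p\,\Phi_j. \tag{5}$$

Write $\rho,\theta,\mu$ for the phase-$j$ quantities. Put $G=G_{j+1}$ and $\eta=\nabla Y=\xi_j-\nabla G$. Since $|\eta|\le B\theta\rho\le\rho/2$, Taylor's theorem gives
$$\Phi_{j+1}\le\Phi_j+p\sum_i\eta(i)\rho(i)^{-p-1}+C_p\theta^2\Phi_j .$$
The contribution of $\xi_j$ to the middle sum has conditional mean zero. For the remaining part, sum by parts:
$$-\sum_i\nabla G(i)\,\rho(i)^{-p-1}=\sum_iG(i-1)\,\nabla(\rho^{-p-1})(i).$$

By (4), $|\nabla\rho|\le\min(\rho/2,\ 2B\theta^3\rho^3/\mu)$. Hence $|\nabla(\rho^{-p-1})|\le C_p\theta^3\rho^{1-p}/\mu$. By Hölder's inequality and (5), the last sum has conditional expectation at most
$$\frac{C_p\theta^3}{\mu}\Bigl(\mathbb E_j\sum_iG(i)^p\Bigr)^{1/p}\Phi_j^{1-1/p}\le C_p\theta^2\Phi_j .$$

Thus $\mathbb E_j\Phi_{j+1}\le(1+C_p\theta_j^2)\Phi_j$. Since $\Phi_1=m$ and $\sum_j\theta_j^2=O(1)$, we get $\mathbb E\Phi_j\le C_pm$ for all $j$. Substitute this into (5). ∎

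### 3.5 Runs of full buckets are short

Call an arc of $r$ buckets *overloaded* if at least $rb'$ keys are sent to it over all $J$ phases. Let $\Lambda(i)$ be the length of the longest overloaded arc containing $i$, or 0 if there is none.

Up to time $\tau_J$, every maximal run of full buckets is overloaded. Indeed, the bucket before the run has never been full, so every key stored in the run was sent to it. A run containing $i$ therefore has length at most $\Lambda(i)$.

**Lemma 5.** For every value of $T$ and every $i$, $\mathbb E\Lambda(i)^p\le C_p$.

*Proof.* Put $e_j=S_j-q_j-\zeta_j$. Summing (2) gives
$$\begin{aligned}\sum_{j\le J}S_j&=\tau_J+1-\rho_J+\xi_J+\sum_{j\le J}\bar\zeta_j+\sum_{j\le J}e_j\\&\le T+1+\sum_{j\le J}\bar\zeta_j+\sum_{j\le J}e_j.\end{aligned} \tag{6}$$
Apply (3) with $\lambda=1/(4b)$ to all buckets and phases. Since $\sum_j\mu_j\le b$, this gives $\Pr[\sum_j\bar\zeta_j>1]\le e^{-m/(8b)}$.

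Next, $e_j(i)=R-\mathbb E_jR$, where $R=S_j(i)-q_j(i)-\chi_j(i)$ satisfies
$$|R|=\bigl(|S_j(i)-q_j(i)|-\mu_j/40\bigr)_+ .$$
Now take $\lambda=1/160$. The Poisson moment generating function gives
$$\mathbb E_je^{\lambda|R|}\le1+2e^{2\mu_j\lambda^2-\lambda\mu_j/40}=1+2e^{-\mu_j/12800}.$$
By Jensen's inequality, $\mathbb E_je^{\lambda e_j(i)}$ is at most the square of this bound. Since $\mu_j\ge2^{J-j}$, the product of these squares over $j$ is at most a constant $C$ independent of $K$. Conditional independence now gives, for any arc $I$ of $r$ buckets,
$$\mathbb E\exp\Bigl(\lambda\sum_{i\in I}\sum_je_j(i)\Bigr)\le C^r.$$

Suppose $I$ is overloaded and $\sum_j\bar\zeta_j\le1$. By (6), the double sum is at least $r(b'-T-2)\ge rK/4$. For large $K$, this has probability at most $2^{-r}$. At most $r$ arcs of length $r$ contain $i$, so
$$\mathbb E\Lambda(i)^p\le\sum_{r\ge1}r^{p+1}2^{-r}+m^pe^{-m/(8b)}\le C_p. \qquad∎$$

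### 3.6 Proof of Theorem 1

Put $D_j(i)=2+G_j(i-1)/\mu_j+\Lambda(i)$. Lemmas 4 and 5 give, for every $T$,
$$\frac1m\,\mathbb E\sum_iD_j(i)^p\le C_p\theta_j^{-p}. \tag{7}$$
Except with probability $ne^{-\Omega(m^2/n)}=\exp(-n^{\Omega(1)})$, we have $|t_k-k/m|\le1$ for all $k\le N$. The exceptional event contributes $o(1)$ to every expected cost. Outside it, $t_N\le b-K+1<\tau_J$.

**Insertions.** Condition on $T$, on $t_k$, and on everything before insertion $k$. Let $j$ be its phase. The key is sent to each $i$ with probability at most $2/m$. If it is sent to $i$, then $z(u)\ge a_{i-1}$, so it travels at most $1+G_j(i-1)/\mu_j$ buckets to get there. It then passes a run of currently full buckets, whose length is at most $\Lambda(i)$.

Its conditional expected cost is therefore $O\bigl(\frac bm\sum_iD_j(i)\bigr)$. Given $T$, at most two phases meet $[k/m-1,k/m+1]$. By (7), the expected cost is $O(b\sqrt J)=O(x\sqrt{\log x})$. A positive query costs no more than the insertion of its key.

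**Planning scans.** Outside the exceptional event, there is at most one index $j$, determined by $k$, for which $\tau_j$ can lie between $t_{k-1}$ and $t_k$. The variable $\tau_j$ has density at most 2 and is independent of these times. So insertion $k$ performs a scan with probability $O(1/m)$. This adds $O(n/m)=O(x)$ to its expected cost.

**Amortized cost.** If phase $j$ meets $[k/m-1,k/m+1]$, then
$$2\mu_j\ge T-k/m-1\ge\frac{n-k}{4m}.$$
Hence $2^j\le8n/(n-k)$. Since $1/\theta_j\le j_0+j$, insertion $k$ has expected cost $O\bigl(x(1+\log\frac n{n-k})\bigr)$. The average over $k$ is $O(x)$.

**Negative queries.** Each signpost records the farthest slot used by a key with that home signpost. A query scans up to that slot.

For an absent key $u$, the point $z=z(u)+1$ is uniform modulo $m$ and independent of the table. Let $i_j$ be the signpost to which $z$ would be sent in phase $j$. Any phase-$j$ key with home signpost $\iota(u)$ was sent to $i_j$ or earlier. So it is stored no later than bucket $i_j+\Lambda(i_j)$.

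The query therefore costs $O(b\max_jD_j(i_j))$. By (7),
$$\mathbb E\max_jD_j(i_j)\le\Bigl(\sum_j\frac2m\,\mathbb E\sum_iD_j(i)^p\Bigr)^{1/p}=O_p\bigl(J^{1/2+1/p}\bigr).$$
Take $p\ge1/\delta$. The algorithm does not depend on $p$.

**Word size.** Choose $T$ on a grid of spacing $n^{-10}$. Round $Y$ down to this grid, so that the reserves are stored exactly. Since $w_j^3/\mu_j\ge1/n$, Lemma 1 still holds with a larger $B$. Round the stored flows up to the grid, and use the unrounded $X-Y$ when summing by parts. This changes (2) by at most $n^{-10}$ and (6) by at most $Jn^{-10}$, which the slack in the inequalities absorbs. Each signpost then holds $O(\log n)$ bits. ∎

## 4. Supporting deletions

A deletion pattern can exploit any dependence between a key's age and its position. We avoid this by making balancing decisions *exchangeable*, so that deleting any prescribed key leaves the same distribution.

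Bansal and Kuszmaul [BaK22] used a related idea for two-choice load balancing. Biasing choices along a dyadic tree appears in [Sho91, Kan26]. A separate area for rare overflows is standard; see [BCF+23].

### 4.1 The placement rule

Let $K$ be a large constant, and put
$$L=\lceil\log_2x\rceil,\qquad m=2^L\Bigl\lfloor\frac n{2^LKxL^2}\Bigr\rfloor .$$
Then $KxL^2\le b\le2KxL^2$. We use exactly $b'$ slots of each bucket.

Group the buckets into *pages* of $2^L$ consecutive buckets, and build a complete binary tree on each page. A node of height $\ell$ has capacity $M_\ell=2^\ell b'$. Write $M=M_L$, so that $Kx^2L^2/2\le M\le x^3$. Put $\gamma_\ell=2^{-\ell}/L$.

**Hashing.** Independently for $\ell=1,\ldots,L$, a hash declares $u$ *mobile at level $\ell$* with probability $\gamma_\ell$. Let $\ell^*$ be its highest mobile level, or 0 if there is none. Put $v(u)=\iota(u)+2^{\ell^*}\bmod m$.

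The page of $u$ is the page containing bucket $v(u)$. The root-to-leaf path to $v(u)$ gives a *default sign*, left or right, at each level. Since $v(u)$ is uniform and independent of the mobility flags, the page, default signs and flags are mutually independent.

**Routing.** A new key arrives at the root of its page. A node whose number of *members* equals its capacity is *full* and rejects the key. Otherwise the key becomes a member. At an internal node it then receives a sign in $\{\pm1\}$ and proceeds to the corresponding child. At a leaf it is stored in the bucket.

A key keeps its memberships and signs until it is deleted, even if a lower node rejects it.

**Signs.** For a node of height $\ell\ge1$, define a distribution on $\{\pm1\}^{M_\ell}$ by
$$\nu_\ell(\sigma)\propto\exp\Bigl(-\gamma_\ell\Bigl|\sum_i\sigma_i\Bigr|\Bigr).$$
Suppose the node has $k<M_\ell$ members. Let $\beta$ be the mean of $\sigma_{k+1}$ under $\nu_\ell$, given that $\sigma_1,\ldots,\sigma_k$ are the members' signs. It depends only on $k$ and the sum of these signs. Flipping one coordinate changes $\nu_\ell$ by a factor of at most $e^{2\gamma_\ell}$, so $|\beta|\le\tanh\gamma_\ell\le\gamma_\ell$.

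A key that is mobile at this level draws a sign with mean $\beta/\gamma_\ell$. Any other key uses its default sign. Overall, the new sign has mean exactly $\beta$.

**Overflow.** A rejected key is an *overflow key*. Each signpost contains one *cell* that can hold such a key. An overflow key takes the first free cell at or after its home signpost.

If all $m$ cells are occupied, the table *fails*. From then on it uses arbitrary free bucket slots and scans the whole table on every operation. We analyze the process in which such a key simply gets no cell. The two processes agree until the first failure.

### 4.2 Rejections are rare

Fix the operation whose cost we wish to bound, and let $u^*$ be its key. Throughout the analysis, condition on the page of $u^*$. The pages of all other keys remain independent and uniform.

Call a page *crowded* if more than $(1-\frac1{4x})M$ present keys belong to it, counting overflow keys. The expected number is at most $(1-\frac1{2x})M+1$. By a Chernoff bound, a given page is crowded at a given time with probability at most
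$$e^{-\Omega(M/x^2)}\le x^{-100}. \tag{8}$$

**Lemma 6.** Condition on the pages of all keys. If a page is not crowded at a given time, then with probability at least $1-x^{-100}$ none of its nodes is full at that time.

*Proof.* Let $\mathcal F_\ell$ record the pages of all keys, together with all flags, default signs and coins at levels above $\ell$. It determines the entire membership history of every node of height $\ell$.

Given $\mathcal F_\ell$, the signs of such a node's $k$ current members are distributed as $k$ coordinates of $\nu_\ell$. This follows by induction on operations:

- An insertion samples the next coordinate from its conditional law. Here we use that the key is new, so its level-$\ell$ randomness is independent of the existing signs.
- A deletion drops a prescribed coordinate, and $\nu_\ell$ is invariant under permutations.

Let $D$ be the sum of the members' signs, and let $r=M_\ell-k$. We claim that
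$$\mathbb E[e^{\pm\lambda D}\mid\mathcal F_\ell]\le2e^{\lambda^2r/2}\qquad\text{for }0\le\lambda\le\gamma_\ell/2. \tag{9}$$
Complete the signs to a sample from $\nu_\ell$, and let $W$ be its total. Given $W$, the $r$ added signs are a sample without replacement. Hoeffding's bound [Hoe63] gives $\mathbb E[e^{\pm\lambda D}\mid W]\le e^{\lambda|W|+\lambda^2r/2}$.

The law of $W$ on $2\mathbb Z$ is proportional to $e^{-\gamma_\ell|W|}$ times a binomial coefficient that is nonincreasing in $|W|$. Dropping that coefficient and renormalizing can only increase the mean of an increasing function of $|W|$. Since $\sum_{y\in2\mathbb Z}e^{-a|y|}=\coth a$,
$$\mathbb Ee^{\gamma_\ell|W|/2}\le\frac{\coth(\gamma_\ell/2)}{\coth\gamma_\ell}\le2 .$$
This proves (9).

Now fix a root-to-leaf path, and let $r_\ell$ be the capacity minus the number of members of its height-$\ell$ node. With $D$ oriented toward the child on the path, we have $r_{\ell-1}\ge(r_\ell-D)/2$. Put
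$$\alpha_0=\frac1{2L},\qquad \alpha_\ell=\frac{\alpha_{\ell-1}}2-\frac{\alpha_{\ell-1}^2}8 .$$
Then $2^{-\ell}/(4L)\le\alpha_\ell\le2^{-\ell}/(2L)$. Applying (9) with $\lambda=\alpha_{\ell-1}/2$ gives
$$\mathbb E[e^{-\alpha_{\ell-1}r_{\ell-1}}\mid\mathcal F_\ell]\le2e^{-\alpha_\ell r_\ell}.$$

The page is not crowded, so $r_L\ge M/(4x)$ and $\alpha_Lr_L\ge KL/32$. For every $\ell$,
$$\Pr[r_\ell=0]\le\mathbb Ee^{-\alpha_\ell r_\ell}\le2^Le^{-KL/32}.$$
Take a union bound over the fewer than $2^{L+1}$ nodes, with $K$ large. ∎

**Lemma 7.** At any given time, the number $Z$ of present overflow keys belonging to $g$ given pages satisfies
$$\mathbb EZ\le2gMx^{-100},\qquad \mathbb Ee^{Z/(2M)}\le\exp(gx^{-40}).$$

*Proof.* For a page $P$, let $Z'_P$ count its present keys that arrived while it was crowded. Let $Z''_P$ count its other present overflow keys. Then $Z\le\sum_P(Z'_P+Z''_P)$.

By (8), $\mathbb EZ'_P\le Mx^{-100}$. Also, $Z'_P$ is at most the number of present keys in $P$, which is a sum of independent indicators with mean at most $M$. Hence $\mathbb Ee^{2Z'_P/M}\le e^4$. Cauchy–Schwarz gives
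$$\mathbb Ee^{Z'_P/M}\le1+e^2\sqrt{Mx^{-100}}\le1+x^{-40}.$$
The indicators "key $u$ belongs to page $P$" are negatively associated [DR98]. Each $Z'_P$ is a nondecreasing function of the indicators for $P$ alone. Therefore $\mathbb E\prod_Pe^{Z'_P/M}\le(1+x^{-40})^g$.

Given the pages of all keys, the $Z''_P$ are independent. Every key that arrives at an uncrowded page becomes a member of its root, so at most $M$ such keys are present. By Lemma 6, $Z''_P/M\in[0,1]$ has conditional mean at most $x^{-100}$. Thus $\mathbb E\prod_Pe^{Z''_P/M}\le(1+2x^{-100})^g$.

Adding the means gives the first claim. Cauchy–Schwarz gives the second. ∎

### 4.3 Overflow keys do not travel far

For $d\le m$, let $f(d)$ be the maximum, over times and signposts $i$, of the probability that cells $i,\ldots,i+d-1$ are all occupied.

A key other than $u^*$ has a home signpost that is uniform and independent of the state at its insertion. So, for any given time and signpost,
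$$\mathbb E\bigl[\#\text{ present keys with that home that passed at least }d\text{ cells}\bigr]\le\Bigl(\frac Nm+1\Bigr)f(d)\le2bf(d). \tag{10}$$

**Lemma 8.** If $5M\ln(8b)\le d\le m$, then $f(d)\le2e^{-d/(5M)}$.

*Proof.* Suppose cells $i,\ldots,i+d-1$ are occupied. Call an occupant *near* if its home signpost lies in $[i-2d,i+d)$, and *far* otherwise.

Near occupants belong to a fixed set of at most $5d$ pages. By Lemma 7, the probability that there are at least $d/2$ of them is at most
$$\exp\bigl(5dx^{-40}-d/(4M)\bigr)\le e^{-d/(5M)}.$$

A far occupant has home $i-d'$ for some $2d<d'<m$ and has passed at least $d'$ cells. By (10) and Markov's inequality,
$$f(d)\le e^{-d/(5M)}+\frac{4b}d\sum_{2d<d'<m}f(d').$$
Use downward induction on $d$. The second term is at most
$$\frac{40bM}d\,e^{-2d/(5M)}\le8b\,e^{-2d/(5M)}\le e^{-d/(5M)}. \qquad∎$$

### 4.4 Proof of Theorem 2

Since $m/M\ge n^{0.1-o(1)}$, Lemma 8 gives $f(m)\le\exp(-n^{0.1-o(1)})$. The table thus fails during the sequence with probability $o(1/n)$. Failure contributes $o(1)$ to each expected cost.

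Each signpost stores the following:

- its cell, including the name of the node that rejected the occupant;
- the number of present overflow keys with this home signpost;
- for at most two assigned nodes of its page, the number of present keys rejected there;
- a bit saying whether its page has any present overflow key.

A scan of a page therefore determines all member counts and sign sums in that page.

Let $Q(u)$ be the node of height $\ell^*$ containing bucket $v(u)$. Above this height $u$ uses default signs, so it is stored in $Q(u)$ unless it is rejected. The buckets of $Q(u)$ lie after $\iota(u)$ and within $2^{\ell^*+1}$ buckets of it.

Every operation starts by scanning from $h(u)$ through $Q(u)$. This has expected cost $O(b)$, because
$$\mathbb E2^{\ell^*}\le1+\sum_{\ell=1}^L\gamma_\ell2^\ell=2 .$$
It then proceeds as follows.

- **Insertion.** Suppose the page has no overflow key and no bucket of $Q(u)$ is full. Then member counts equal the numbers of stored keys, and no node on the route is full. The scan has supplied everything needed to place the key. Otherwise, scan the whole page, apply the placement rule, and update the metadata.
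- **Query.** If $u$ has not been found, continue until it is found or all overflow keys with home signpost $\iota(u)$ have been seen.
- **Deletion.** Find and erase the key. If it was an overflow key, scan its page and update the metadata.

Consider the operation on $u^*$. Work beyond the initial scan is needed only if its page or a neighboring page has an overflow key or a full node. By (8) and Lemmas 6 and 7, this has probability $O(x^{-97})$.

The extra work is then $O(M+b\Delta)$, where $\Delta$ is the number of cells passed in looking for a free cell or an overflow key. Given its page, $u^*$ has at most $2^{L+1}$ possible home signposts. By (10),
$$\Pr[\Delta\ge d]\le2^{L+1}(2b+1)f(d).$$
Use the bound $O(x^{-97})$ for $d<x^4$ and Lemma 8 for $d\ge x^4$. The expected extra work is $o(1)$.

Every operation therefore has expected cost $O(b)=O(x\log^2x)$. ∎

## 5. Deletions are strictly harder

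We use Shor's lower bound for up-right matching [Sho86]; see also [RT88]. Braverman and Kuszmaul [BrK24] used an equivalent estimate to analyze tombstones.

**Fact.** Choose $k$ independent uniform points in the unit square, and color them red or blue independently and uniformly. A maximum matching of blue points to red points above and to their right leaves $\Omega(\sqrt k\log^{3/4}k)$ blue points unmatched in expectation.

*Proof of Theorem 3.* For a small constant $a>0$, put
$$W=\lfloor ax^{3/2}\log^{3/4}x\rfloor,\qquad R=\lceil xn/W\rceil .$$
Insert $N$ keys. Then perform $R$ rounds, each of which deletes a uniformly random present key and inserts a new key. Suppose every key has expected displacement at most $c$ on every fixed sequence of this form.

We may generate the deletion in round $t$ as follows. Choose a uniform slot $d_t$. If it holds a key, delete that key. Otherwise call the round a *miss*, and delete a uniformly random key. Each key is chosen with probability $1/N$ whatever the state, so the operation sequence is independent of the hashes and the algorithm's coins. Let $h_t$ be the home of the new key. All the $d_t$ and $h_t$ are independent and uniform.

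Choose an independent uniform arc $I$ of $W$ slots. Draw a blue point $(h_t,-t)$ whenever $h_t\in I$, and a red point $(d_t,-t)$ whenever $d_t\in I$. Discard the rounds that produce both points. Their expected number is $R(W/n)^2=O(1)$. Break horizontal ties at random.

The remaining points have the same relative order and colors, in distribution, as those in the Fact. With probability at least $1/2$ there are at least $x$ of them. So every up-right matching leaves at least $c_0\sqrt x\log^{3/4}x$ blue points unmatched in expectation, for an absolute $c_0>0$.

The table defines such a matching: match each insertion to the deletion that most recently vacated its slot. A blue point lacks a valid match only in the following cases.

1. The key passes the right end of $I$. Since $I$ is uniform, the expected number of such keys is at most $Rc/n\le2cx/W$.
2. The key uses a slot of $I$ that has held no key since the rounds began. The expected number is at most $(n-N)W/n\le2W/x$.
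3. The key uses a slot of $I$ vacated in a miss or a discarded round. The expected number is at most $R(2/x)(W/n)+O(1)=O(1)$.
4. The two points have a horizontal tie. The expected number of tied pairs is at most $R^2W/n^2=O(\sqrt x)$.

Therefore
$$c_0\sqrt x\log^{3/4}x\le\frac{2cx}W+\frac{2W}x+O(\sqrt x).$$
Taking $a=c_0/4$ gives $c=\Omega(x\log^{3/2}x)$. ∎

## 6. Nonuniform hashing does not help

We follow the argument of [KKW26]. The added step shows that any efficient hash distribution gives enough mass to almost every block.

Let $A\subseteq\mathbb Z_n$ have size $(1-\varepsilon)n$, where $0<\varepsilon\le1/100$. Let $I_1,I_2$ be adjacent arcs of $s$ slots at a uniform position. Call the pair *live* if $A$ has density at least $1-100\varepsilon$ in $I_1\cup I_2$. By Markov's inequality, this has probability at least $0.99$. Put
$$\Delta_s(A)=\frac1s\,\mathbb E\Bigl[\bigl||A\cap I_1|-|A\cap I_2|\bigr|\,\mathbf 1_{\rm live}\Bigr].$$
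We use the following inequality from [KKW26, Section 7.2], which is based on [BCF+22]:
$$\sum_{s\le n/8,\ s\text{ a power of two}}\Delta_s(A)^2=O(\varepsilon^2).$$

*Proof of Theorem 4.* Let $\pi$ be the hash distribution, and let $c$ be the largest expected distance of a key from its home. We may assume $c\le x\log x$. Let $A$ be the final occupied set, so $\varepsilon=\Theta(1/x)$. By the inequality above and Jensen's inequality, some fixed power of two $s\in[x^{1.1},x^{1.9}]$ satisfies
$$\mathbb E\Delta_s(A)\le\frac{C}{x\sqrt{\log x}}$$
for an absolute constant $C$.

Choose $I_1,I_2$ independently of the execution. Route each key along a shortest path from its home to its slot. Any $t$ given insertions cross each of the three block boundaries at most $ct/n$ times in expectation.

Every key stored in $I_1$ either has its home there or crosses one of its boundaries. Hence
$$\mathbb E\bigl(s-N\pi(I_1)\bigr)_+\le\varepsilon s+2c=o(s),$$
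and likewise for $I_2$. With probability $1-o(1)$, both arcs therefore have $\pi$-mass at least $s/(2n)$.

Put $\sigma=8Cs/(x\sqrt{\log x})$ and $t=\lceil\sigma^2n/s\rceil\le N$. Let $D_0$ and $D_1$ be the occupancy differences between the arcs before and after the last $t$ insertions. Let $Z$ be the corresponding difference in the numbers of those insertions' homes.

Condition on the arcs and on the first $N-t$ insertions. If both masses are at least $s/(2n)$, then $Z$ is a sum of independent $\{0,\pm1\}$ variables with total variance at least $ts/n\ge\sigma^2$. Since $\sigma\to\infty$ with $x$, the Berry–Esseen theorem gives $|D_0+Z|\ge\sigma$ with conditional probability at least $0.3$. Consequently,
$$\mathbb E\bigl[|D_0+Z|\mathbf 1_{\rm live}\bigr]\ge\sigma/4,\qquad \mathbb E\bigl[|D_1|\mathbf 1_{\rm live}\bigr]=s\,\mathbb E\Delta_s(A)\le\sigma/8 .$$

Finally, $|D_0+Z-D_1|$ is at most the number of boundary crossings by the last $t$ keys, with the middle boundary counted twice. Thus $4ct/n\ge\sigma/8$, and $c=\Omega(s/\sigma)=\Omega(x\sqrt{\log x})$. ∎

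## References

- **[BaK22]** N. Bansal and W. Kuszmaul. Balanced allocations: The heavily loaded case with deletions. FOCS 2022. arXiv:2205.06558.
- **[BCF+22]** M. Bender, A. Conway, M. Farach-Colton, H. Komlós, W. Kuszmaul and N. Wein. Online list labeling: Breaking the $\log^2n$ barrier. FOCS 2022.
- **[BCF+23]** M. Bender, A. Conway, M. Farach-Colton, W. Kuszmaul and G. Tagliavini. Iceberg hashing: Optimizing many hash-table criteria at once. J. ACM 70(6), 2023.
- **[BKK21]** M. Bender, B. Kuszmaul and W. Kuszmaul. Linear probing revisited: Tombstones mark the death of primary clustering. arXiv:2107.01250.
- **[BrK24]** M. Braverman and W. Kuszmaul. Tight analyses of ordered and unordered linear probing. FOCS 2024. arXiv:2501.11582.
- **[CGS93]** E. Coffman, E. Gilbert and P. Shor. A selection-replacement process on the circle. Ann. Appl. Probab. 3, 1993.
- **[DR98]** D. Dubhashi and D. Ranjan. Balls and bins: A study in negative dependence. Random Structures & Algorithms 13, 1998.
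- **[Hoe63]** W. Hoeffding. Probability inequalities for sums of bounded random variables. J. Amer. Statist. Assoc. 58, 1963.
- **[Kan26]** Y. Kanoria. Near-clairvoyant dynamic two-sided matching on the line. arXiv:2611.39087.
- **[KKW26]** A. Krapivin, W. Kuszmaul and Y. Wang. Linear probing with non-greedy insertions. arXiv:2607.17494.
- **[Knu63]** D. Knuth. Notes on "open" addressing. Manuscript, 1963.
- **[RT88]** W. Rhee and M. Talagrand. Exact bounds for the stochastic upward matching problem. Trans. Amer. Math. Soc. 307, 1988.
- **[San18]** P. Sanders. Hashing with linear probing and referential integrity. arXiv:1808.04602.
- **[Sho86]** P. Shor. The average-case analysis of some on-line algorithms for bin packing. Combinatorica 6, 1986.
- **[Sho91]** P. Shor. How to pack better than Best Fit: Tight bounds for average-case on-line bin packing. FOCS 1991.
- **[Zam26]** O. Zamir. Locality in open addressing hash tables. Preprint, 2026. The result and question are cited as described in [KKW26].
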